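\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage{algorithm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{assumption}{A\ignorespaces}

\newcommand{\calM}{\mathcal{M}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\grad}{\mathrm{grad}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\sg}{\mathrm{sg}}
\newcommand{\flow}{f_{\mathrm{low}}}
\newcommand{\fhigh}{f_{\mathrm{high}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\aref}[1]{A\ref{#1}}

\title{The evaluation complexity of saddle points on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cubic regularization finds an $\eps$-critical point of a lower-bounded function with Lipschitz continuous Hessian in $O(\eps^{-3/2})$ evaluations, on any complete Riemannian manifold, and this rate is optimal. Boundedness from below is the case $k=0$ of the min--max principle, which obtains critical points from $k$-dimensional linking. The case $k=1$ is the mountain pass theorem. We determine the dimension-free evaluation complexity of this principle for every $k$. For $k=1$, we give a deterministic algorithm which finds an approximate saddle point of index one in $O(\eps^{-3})$ evaluations, on any complete manifold of bounded curvature, with no nondegeneracy assumption. We show that this rate is optimal. For each fixed $k\geq 2$, the complexity is $2^{\Theta(\eps^{-3/2})}$. The lower bounds hold in Euclidean space, for randomized algorithms which see derivatives of all orders and may return any $\eps$-critical point.
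\end{abstract}

\section{Introduction}

The worst-case behavior of second-order methods is well understood when the cost function is bounded below. Suppose that $f$ has an $L$-Lipschitz continuous Hessian and that $f(x_0)-\inf f\leq\Delta$. Then cubic regularization reaches an \emph{$\eps$-critical point}, meaning a point where the gradient has norm at most $\eps$, after $O(1+N)$ evaluations of $f$ and its derivatives, where
\begin{align}
 N=\frac{\Delta\sqrt{L}}{\eps^{3/2}} \label{eq:N}
\end{align}
\citep{NP06,CGT11}. In high dimension no algorithm does better \citep{CDHS20}. \citet{ABBC21} proved that adaptive regularization with cubics (ARC) retains this bound on every complete Riemannian manifold $\calM$.

A lower bound on $f$ is only the simplest reason for critical points to exist. Suppose we know that $f\geq\flow$ only on the zero set of a map $\pi\colon\calM\to\reals^k$. Suppose also that we know a $k$-dimensional disc on which $f\leq\flow+\Delta$, and whose boundary lies below the level $\flow$ and winds around that zero set. This configuration is called \emph{linking}, and it forces $f$ to have $\eps$-critical points for every $\eps>0$. For $k=0$ the disc is a point and we recover the setting of ARC. For $k=1$ we obtain the mountain pass theorem of \citet{AR73}, and for larger $k$ the saddle point theorems in \citep{Rab86}.

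The critical points obtained in this way include transition states in chemistry, higher eigenvectors of nonlinear eigenvalue problems on spheres, and first-order equilibria of min--max problems in which the maximizing player controls $k$ variables. Descent methods are designed to avoid them. In this paper we determine how many evaluations they cost:
\begin{center}
\begin{tabular}{lll}
\hline
Linking & Evaluations & Reference\\
\hline
$k=0$ (minimization) & $\Theta(N)$ & \citet{ABBC21,CDHS20}\\
$k=1$ (mountain pass) & $\Theta(N^2)$ & Theorems~\ref{thm:one} and~\ref{thm:lower}\\
fixed $k\geq2$ & $2^{\Theta(N)}$ & Theorems~\ref{thm:k} and~\ref{thm:lower}\\
\hline
\end{tabular}
\end{center}
Thus, polynomial dimension-free guarantees extend from minimizers to mountain passes, at exactly the square of the price, and they extend no further.

Section~\ref{sec:algo} states the assumptions and the mountain pass algorithm, which Section~\ref{sec:one} analyzes. Section~\ref{sec:k} treats general $k$. Sections~\ref{sec:hard} and~\ref{sec:lower} prove the lower bounds.

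\subsection*{Main results}

Let $\lambda_1(x)\leq\lambda_2(x)\leq\cdots$ be the eigenvalues of the Riemannian Hessian $\Hess f(x)$. We write $\fhigh=\flow+\Delta$ and $\delta=\eps^{3/2}/\sqrt L$, so that $N=\Delta/\delta$. The number $\ell$ is a Lipschitz constant for the parameterization of the given disc.

\begin{theorem}\label{thm:one}
Let $\calM$ be a complete Riemannian manifold and let $\eps>0$. Suppose that
\begin{enumerate}
 \item[a)] $f$ has an $L$-Lipschitz continuous Hessian (\aref{a:lip}),
 \item[b)] we are given a linking with $k=1$ (\aref{a:link}), and
 \item[c)] the sectional curvatures are at most $L/\eps$ in absolute value (\aref{a:curv}).
\end{enumerate}
Then Algorithm~\ref{algo} returns a point $x$ with $\flow-\delta\leq f(x)\leq\fhigh+\delta$ and
\begin{align}
 \|\grad f(x)\|\leq\eps,\qquad \lambda_1(x)\leq\sqrt{L\eps},\qquad \lambda_2(x)\geq-\sqrt{L\eps}. \label{eq:target}
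\end{align}
It evaluates $f$, $\grad f$ and $\Hess f$ at no more than $C(1+N)\big(1+N+\log(1+\ell\sqrt{L/\eps})\big)$ points, where $C$ is an absolute constant.
\end{theorem}

Conditions~\eqref{eq:target} play the role, for index one, of approximate second-order criticality. If $f$ is a Morse function on a compact manifold, then as $\eps\to0$ the points which satisfy them approach the critical points of index exactly one. On a manifold of bounded curvature, condition c) holds for all small $\eps$. Neither curvature nor dimension appears in the bound.

Here is a typical use. Let $x_0$ be a local minimizer with $\lambda_1(x_0)\geq\mu>0$, and take any Lipschitz path from $x_0$ to a point $x_1\neq x_0$ with $f(x_1)\leq f(x_0)$. At distance $d$ from $x_0$ we have $f\geq f(x_0)+\mu d^2/2-Ld^3/6$. Hence b) holds for $\eps\leq\mu^2/(2L)$, with $\pi=\dist(\cdot,x_0)-2\mu/L$ and $\flow=f(x_0)+2\mu^3/(3L^2)$.

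For larger $k$ there is still a dimension-free bound, but it is exponential.

\begin{theorem}\label{thm:k}
Under \aref{a:lip}, \aref{a:link} and \aref{a:curv} with any $k\geq1$, a deterministic algorithm finds an $\eps$-critical point with at most $\big((1+\ell\sqrt{L/\eps})\,2^{C(1+N)}\big)^k$ evaluations, where $C$ is an absolute constant.
\end{theorem}

Both rates are sharp.

\begin{theorem}\label{thm:lower}
There are absolute constants $c,C>0$ with the following property. Let $k\geq1$ and let $L,\Delta,\eps>0$ satisfy $N\geq C$. For some $d\leq CN$, there is a random $C^\infty$ function $f\colon\reals^k\times\reals^d\to\reals$ such that
\begin{enumerate}
 \item[a)] $f$ has an $L$-Lipschitz continuous Hessian;
 \item[b)] $f(0,x)\geq-\Delta$ for all $x$, $f(y,0)\leq0$ for all $y$, and $f(y,0)\leq-2\Delta$ if $\|y\|\geq5\Delta/\eps$;
 \item[c)] if a randomized algorithm makes at most $Q$ queries, each of which reveals the value and all derivatives of $f$ at one point, and returns an $\eps$-critical point with probability at least $1/2$, then $Q\geq cN^2$ when $k=1$, and $Q\geq2^{cN}$ when $k\geq2$.
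\end{enumerate}
\end{theorem}

These functions satisfy our assumptions with $\pi(y,x)=y$ and a flat disc for which $\ell\sqrt{L/\eps}=5N$. So the difficulty does not come from the size of the disc. Read as statements about unconstrained nonconvex--nonconcave problems $\min_x\max_y f(y,x)$ satisfying a) and b), the theorems say that one maximization variable is tractable and two are not.

Our bounds count evaluations. The algorithms use the exponential map and know $L$, and the absolute constants are large. The point returned in Theorem~\ref{thm:one} need not be the lowest pass, just as ARC need not return a global minimizer. For $k\geq2$ we determine the exponent only up to a factor depending on $k$.

\subsection*{Related work}

Complexity theory on manifolds has concentrated on minimization. Closest to us is the analysis of ARC by \citet{ABBC21}, whose Lipschitz condition and Taylor estimates we use. Later work such as \citep{GR24,DJSB26} studies how quickly saddle points can be escaped.

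In critical point theory, \citet{FG92} proved that mountain pass geometry yields approximate critical points with approximate second-order information. Theorem~\ref{thm:one} is an algorithmic counterpart of such existence results.

Numerical methods for saddle points fall in two groups. Some move a single point, such as the dimer method \citep{HJ99}, gentlest ascent dynamics \citep{EZ11} and its high-index versions \citep{YZZ19}. Their general guarantees are local, and \citet{LO17} exhibit obstructions to global convergence. Others deform paths or level sets \citep{CM93,ERV02,MM04,LP11}. The idea of bisecting between points whose descents end in different places is due to earlier authors: see \citep{BT07}, and edge tracking in fluid dynamics \citep{SYE06}. We add a rerouting step which lowers a path by an amount of order $\delta$, keeps it short, and otherwise certifies~\eqref{eq:target}. We know of no earlier dimension-free polynomial bound for~\eqref{eq:target} under comparable assumptions, and of no earlier lower bound separating this task from minimization.

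Lower bounds for minimization are given by \citet{CDHS20} in high dimension, and by \citet{Vav93}, \citet{BM24} and \citet{HZ25} in low dimension. \citet{HPV89} proved exponential lower bounds for Brouwer fixed points. \citet{DSZ21} did so for constrained min--max problems in which the dimensions of both players grow.

Our construction borrows several ideas. A chain which reveals its links one by one is the basic device of \citet{CDHS20}. A hidden channel in a background which slopes back to the start appears in \citep{Vav93}, and the strip in Section~\ref{sec:lower} is a randomized form of the argument in \citep{HPV89}. Iterating a folding map to get an exponentially long valley is the idea behind Nesterov's Chebyshev--Rosenbrock function \citep[see][]{GO12}. Letting old coordinates grow resembles the embedding of trees by \citet{Bou86}. The new point is to combine these without creating any spurious approximate critical point, and with only a constant loss in $N$.

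\section{Bisection and rerouting on manifolds}\label{sec:algo}

Throughout, $\calM$ is a complete Riemannian manifold of dimension at least two. For $s\in\T_x\calM$, let $P_s$ be parallel transport along $t\mapsto\Exp_x(ts)$ from $t=0$ to $t=1$.

\begin{assumption}\label{a:lip}
The function $f$ is twice continuously differentiable, and for all $x$ and $s$ we have $\|P_s^{-1}\circ\Hess f(\Exp_x(s))\circ P_s-\Hess f(x)\|\leq L\|s\|$.
\end{assumption}

\begin{assumption}\label{a:link}
We are given numbers $\flow$ and $\fhigh=\flow+\Delta$, a continuous map $\pi\colon\calM\to\reals^k$, and an $\ell$-Lipschitz map $\gamma$ from the closed unit ball $\mathbb{B}^k$ to $\calM$, such that:
\begin{enumerate}
 \item[(i)] $f\geq\flow$ wherever $\pi=0$;
 \item[(ii)] $f\circ\gamma\leq\fhigh$ on $\mathbb{B}^k$, and $f\circ\gamma\leq\flow-\delta$ on $\partial\mathbb{B}^k$;
 \item[(iii)] $\pi\circ\gamma\colon\partial\mathbb{B}^k\to\reals^k\setminus\{0\}$ has nonzero degree.
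\end{enumerate}
For $k=1$, condition (iii) says that $\pi$ has opposite signs at the two ends of the path $\gamma$.
\end{assumption}

\begin{assumption}\label{a:curv}
The sectional curvatures of $\calM$ lie in $[-L/\eps,L/\eps]$.
\end{assumption}

\paragraph{Units.}
In Sections~\ref{sec:algo}--\ref{sec:k} and Appendix~\ref{app:algo}, we divide distances by $\rho=10^{-5}\sqrt{\eps/L}$ and values of $f$ by $L\rho^3$. In these units,
\begin{align*}
 L=1,\qquad \sqrt{L\eps}=10^5,\qquad \eps=10^{10},\qquad \delta=10^{15},\qquad \Delta=10^{15}N,
\end{align*}
and sectional curvatures are at most $10^{-10}$ in absolute value. Define the model
\begin{align*}
 q_x(s)=f(x)+\inner{\grad f(x)}{s}+\tfrac12\inner{s}{\Hess f(x)[s]}.
\end{align*}
For $y=\Exp_x(s)$, assumption \aref{a:lip} gives
\begin{align}
 |f(y)-q_x(s)|\leq\tfrac16\|s\|^3,\quad
 \|P_s^{-1}\grad f(y)-\nabla q_x(s)\|\leq\tfrac12\|s\|^2,\quad
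 |\lambda_j(y)-\lambda_j(x)|\leq\|s\|. \label{eq:taylor}
\end{align}
The first two estimates are from \citep[\S3]{ABBC21}, and the third is Weyl's inequality. We need three further facts. Their proofs are in Appendix~\ref{app:algo}.

\begin{lemma}\label{lem:jacobi}
Let $\|s\|\leq10$, and let $J$ be a Jacobi field along $t\mapsto\Exp_x(ts)$, expressed in a parallel frame. Then $\|J(1)-J(0)-J'(0)\|\leq\frac12(\|J(0)\|+\|J'(0)\|)$. In particular, the singular values of $\mathrm{D}\Exp_x(s)$ lie in $[1/2,3/2]$.
\end{lemma}

\begin{lemma}\label{lem:tr}
Let $q$ be a quadratic function on a Euclidean affine space. Let $p'$ minimize $q$ over the closed unit ball around $p$, and let $d=q(p)-q(p')$. Then $q\leq q(p)$ on the segment $[p,p']$, $\|\nabla q(p')\|\leq2d$, and $\nabla^2q\succeq-2dI$.
\end{lemma}

Suppose that $\lambda_1(x)<0$, with unit eigenvector $v$. The affine hyperplane $\{s:\inner{\nabla q_x(s)}{v}=0\}$ is orthogonal to $v$. We call it the \emph{ridge}. If $a$ and $b$ lie in the same closed half-space bounded by the ridge, choose the sign of $v$ so that $\inner{\nabla q_x}{v}\leq0$ at both. With $\tau=\|a-b\|/2$, the \emph{detour} from $a$ to $b$ is the polygonal path through $a$, $a+\tau v$, $b+\tau v$ and $b$.

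\begin{lemma}\label{lem:detour}
The detour has length $2\|a-b\|$, and $q_x\leq\max(q_x(a),q_x(b))$ along it.
\end{lemma}

\paragraph{Descents.}
Call $x$ \emph{low} if $f(x)<\flow-10^5$. If $x$ is not low and $\|\grad f(x)\|\leq3000$, call it
\begin{align*}
 \text{\emph{flat} if } -3000\leq\lambda_1(x)\leq10^5,\qquad\text{and a \emph{well} if }\lambda_1(x)>10^5.
\end{align*}
Points of these three kinds are \emph{terminal}. For any other $x$, let $x^+=\Exp_x(s)$, where $s$ minimizes $q_x$ over the unit ball, with ties broken by a fixed rule. The \emph{descent} from $x$ iterates this step until it reaches a terminal point. It plays the role of ARC; we use a fixed radius so that all steps are short.

If the model decreases by at least $1001$, then $f(x^+)\leq f(x)-1000$. Otherwise, Lemma~\ref{lem:tr} and~\eqref{eq:taylor} give $\|\grad f(x^+)\|\leq2003$ and $\lambda_1(x^+)\geq-2003$. Thus, for nonterminal $x$,
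\begin{align}
 f(x^+)\leq f(x)-1000\qquad\text{or}\qquad x^+\text{ is terminal.} \label{eq:step}
\end{align}
Moreover $f\leq f(x)+1/6$ along the step. Hence $f\leq f(x)+1$ along the whole descent from $x$. If $f(x)\leq\fhigh$, the descent uses $O(1+N)$ evaluations.

A flat point satisfies~\eqref{eq:target}, so the algorithm stops when it meets one. A well does not, and we must be able to continue past it. By~\eqref{eq:taylor}, a point $y$ at distance $d$ from a well $w$ has $f(y)-f(w)\geq-3000d+5\cdot10^4d^2-d^3/6$. Therefore
\begin{align}
 f(y)\geq f(w)-3000\ \text{ if } d\leq1,\qquad f(y)\geq f(w)+4\cdot10^4\ \text{ if } 1\leq d\leq10. \label{eq:well}
\end{align}
Applying the second inequality in both directions shows that no two wells are at a distance in $[1,10]$. So being at distance less than $1$ is an equivalence relation on wells. The algorithm stores the first well it meets in each class, as the \emph{representative} of that class.

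\paragraph{Colors.}
Let $k=1$, and count zero as positive. The \emph{color} of a low point is the sign of $\pi$ there. The color of a well is the sign of $\pi$ at its representative. The color of a nonterminal point is the color of the end of its descent. Algorithm~\ref{algo} maintains a path whose ends have different colors, and lowers it in each round.

\begin{algorithm}[t]
\caption{Bisection and rerouting (in the units of Section~\ref{sec:algo})}\label{algo}
Set $c=\gamma$ and $h=\fhigh$, and color the ends of $c$. If a descent ever meets a flat point, return that point. Repeat the following round.
\begin{enumerate}
\item While $c$ is longer than $1$, color its midpoint and keep the half whose ends have different colors. Let $x,y$ be the ends of the final $c$.
\item Let $x'=x$ if $x$ is terminal, and $x'=x^+$ otherwise. Define $y'$ likewise. Extend $c$ by these steps to a path from $x'$ to $y'$. Lift it through $\Exp_x$, sending $x$ to $0$. Let $a,b\in\T_x\calM$ be the ends of the lift.
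\item Choose a path $\tilde c$ from $a$ to $b$:
 \begin{itemize}
 \item If $\lambda_1(x)\geq0$, take the segment.
 \item If $\lambda_1(x)<0$ and $a,b$ are on the same closed side of the ridge, take the detour.
 \item Otherwise, let $p$ minimize $q_x$ among points of the ridge of norm at most $4$. Let $p'$ minimize $q_x$ among points of the ridge within distance $1$ of $p$. If $q_x(p')>h-500$, return $\Exp_x(p')$. If not, take the detour from $a$ to $p'$, then the detour from $p'$ to $b$.
 \end{itemize}
\item Replace $c$ by $\Exp_x\circ\,\tilde c$ and $h$ by $h-300$.
\end{enumerate}
\end{algorithm}

\section{Analysis for mountain passes}\label{sec:one}

We first show that colors cannot change well below the level $\flow$. All statements about colors refer to a run which has not yet met a flat point.

\begin{lemma}\label{lem:color}
If $f(x)<\flow-3001$, then the color of $x$ is the sign of $\pi(x)$. Consequently, if the ends of a path have different colors and $f\leq h$ along it, then $h\geq\flow-3001$.
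\end{lemma}

\begin{proof}
We have $f\leq f(x)+1$ along the descent from $x$. If the descent ends at a well $w$, continue along a shortest geodesic to its representative $w'$. On this geodesic $f$ is convex by~\eqref{eq:taylor}, and $f(w')\leq f(w)+3000$ by~\eqref{eq:well}. Thus $x$ is joined to the point which defines its color by a path on which $f<\flow$. By \aref{a:link}(i), $\pi$ does not vanish on this path. This proves the first claim. The second follows because $\pi$ has constant sign on any path below the level $\flow$.
\end{proof}

The next lemma shows that wells cannot hold up the ends of the path.

\begin{lemma}\label{lem:ends}
Suppose that $f\leq h$ along $c$ and that the ends of $c$ have different colors. Then step~2 gives $f(x')\leq h-1000$ and $f(y')\leq h-1000$.
\end{lemma}

\begin{proof}
By symmetry, suppose that $f(x')>h-1000$. By~\eqref{eq:step}, $x'$ is terminal. It is not low, by Lemma~\ref{lem:color}. It is not flat, since the descent from $x$ has already been run. So $x'$ is a well.

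Every iterate of the descent from $y$ has value at most $h+1<f(x')+1001$. We have $\dist(y,x')\leq2$, and steps have length at most $1$. By~\eqref{eq:well} and induction, all these iterates are at distance less than $1$ from $x'$. By~\eqref{eq:well} again, their values exceed $h-4000$, so none of them is low. Hence the descent from $y$ ends at a well equivalent to $x'$. Then $x$ and $y$ have the same color, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
We show by induction that each round starts with $f\leq h$ along $c$ and with ends of different colors. For the first round, this follows from \aref{a:link} and Lemma~\ref{lem:color}.

Consider a round. On the extended path of step~2 we have $f\leq h+1$, and each of its points is within arc length $2$ of $x$. By Lemma~\ref{lem:jacobi}, $\Exp_x$ is a local diffeomorphism on the ball of radius $10$, and its local inverses at most double lengths. So the lift exists and stays in the ball of radius $4$. On that ball, the model error is less than $11$. With Lemma~\ref{lem:ends}, this gives
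\begin{align}
 q_x\leq h+12\ \text{ along the lift},\qquad \max(q_x(a),q_x(b))\leq h-989. \label{eq:lift}
\end{align}

Suppose that step~3 returns a point. Then $a$ and $b$ are on opposite sides of the ridge, so the lift crosses the ridge and $q_x(p)\leq h+12$. Hence $q_x(p)-q_x(p')<512$. Apply Lemma~\ref{lem:tr} to the restriction of $q_x$ to the ridge. This restriction has the same gradient as $q_x$, by definition of the ridge, and the least eigenvalue of its Hessian is $\lambda_2(x)$. Thus $\|\nabla q_x(p')\|\leq1024$ and $\lambda_2(x)\geq-1024$. Since $\|p'\|\leq5$ and $\lambda_1(x)<0$, estimate~\eqref{eq:taylor} shows that $\hat x=\Exp_x(p')$ satisfies
\begin{align*}
 \|\grad f(\hat x)\|\leq1037,\qquad\lambda_1(\hat x)\leq5,\qquad\lambda_2(\hat x)\geq-1029,\qquad h-521\leq f(\hat x)\leq h+33.
\end{align*}
As $\flow-3001\leq h\leq\fhigh$, the point $\hat x$ has all the required properties. So does any flat point met by a descent, since its value lies in $[\flow-10^5,\fhigh+1]$.

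Suppose now that the round does not return a point. By~\eqref{eq:lift}, and by convexity or Lemma~\ref{lem:detour}, we have $q_x\leq h-500$ along $\tilde c$. This path has length at most $36$ and stays in the ball of radius $10$, where the model error is less than $167$. So $f\leq h-300$ along the new path, which has length at most $54$. Its ends $x'$ and $y'$ have the colors of $x$ and $y$. This completes the induction.

By Lemma~\ref{lem:color}, there are at most $1+(\Delta+3001)/300=O(1+N)$ rounds. The first uses $O(1+\log(1+\ell))$ descents, and each later one uses at most six. Every descent costs $O(1+N)$ evaluations. Returning to the original units gives the stated bound.
\end{proof}

\section{Analysis for linking of any dimension}\label{sec:k}

For $k\geq2$ we descend from every point of a fine net of the disc. This requires a descent step which depends on $x$ in a Lipschitz way, even though the Hessian may be unbounded. We use a smoothed form of the saddle-free Newton step \citep{DPG14}. With $g=\grad f(x)$ and $H=\Hess f(x)$, define
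\begin{align*}
 A=(H^2+4I)^{1/2},\qquad w=A^{-1}g,\qquad s(x)=-\frac{w}{\max(1,\|w\|)},\qquad\Phi(x)=\Exp_x(s(x)).
\end{align*}
The following lemma is proved in Appendix~\ref{app:algo}.

\begin{lemma}\label{lem:phi}
Under \aref{a:lip} and \aref{a:curv}:
\begin{enumerate}
 \item[(i)] $f(\Exp_x(ts(x)))\leq f(x)-\frac56t\|s(x)\|^2$ for $t\in[0,1]$;
 \item[(ii)] if $\|s(x)\|<1$, then $\Exp_x(-HA^{-1}w)$ is $\eps$-critical;
 \item[(iii)] $x\mapsto\|s(x)\|$ is $2$-Lipschitz, and $\Phi$ is $5$-Lipschitz.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:k}]
Let $m=\lceil5\Delta\rceil+1$. Partial steps give a homotopy from $\gamma$ to $\Phi^m\circ\gamma$. By Lemma~\ref{lem:phi}(i), it keeps the boundary of the disc below the level $\flow$, hence away from the zero set of $\pi$. So $\pi\circ\Phi^m\circ\gamma$ has nonzero degree on $\partial\mathbb{B}^k$, and vanishes at some $\theta\in\mathbb{B}^k$.

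Write $x_j=\Phi^j(\gamma(\theta))$. Then $f(x_m)\geq\flow$, so $\frac56\sum_{j<m}\|s(x_j)\|^2\leq\Delta$. It follows that $\|s(x_j)\|<1/2$ for some $j<m$.

The algorithm runs $m$ steps of $\Phi$ from $\gamma(\theta')$, for every $\theta'$ in a $5^{-m}/(4\ell)$-net of $\mathbb{B}^k$. By Lemma~\ref{lem:phi}(iii), one of the iterates is within distance $1/4$ of $x_j$, and therefore has $\|s\|<1$. Lemma~\ref{lem:phi}(ii) then supplies an $\eps$-critical point. The net can be chosen with at most $(1+8\ell5^m)^k$ points, and $m=O(1+N)$.
\end{proof}

\section{A family of hard cost functions}\label{sec:hard}

From now on we work in Euclidean space, with $k\in\{1,2\}$. Fix an integer $n\geq1$, and set $T=2n+1$ and $W=2^{n+1}$. The variables are a clock $t\in\reals$ and \emph{levels} $z_0,\ldots,z_T\in\reals^k$. The letter $C$ denotes absolute constants.

The idea is as follows. As the clock advances, it switches on one relation per level. While the active relations hold, advancing the clock lowers the cost. If one of them fails badly, turning the clock back lowers the cost. The first $n$ relations define a valley which is a folded copy of a grid of side $W$. The next $n$ demand a password, which depends on the position in the grid. The last level holds a label, and the clock can stall only where labels disagree.

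\paragraph{Building blocks.}
Fix $C^\infty$ functions of one variable with the following properties. They act on vectors componentwise.
\begin{itemize}
 \item $\omega$ is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$, with $0\leq\omega'\leq2$. Let $\chi(s)=\int_{-\infty}^s\omega$.
 \item $\Psi$ is nondecreasing, with $\Psi(s)=s$ for $s\leq3/4$ and $\Psi(s)=1$ for $s\geq1$.
 \item $\sigma$ is odd and nondecreasing, with $\sigma(s)=s$ on $[0,8]$ and $\sigma(s)=9$ for $s\geq9$.
 \item $\sg$ is odd and nondecreasing, with $\sg(s)=1$ for $s\geq1$.
 \item $\alpha$ has values in $[0,1]$, equals $1$ for $|s|\leq4$, and equals $0$ for $|s|\geq5$.
 \item $\phi$ has values in $[-6,6]$, equals $-6$ for $|s|\leq2$, and equals $6$ for $|s|\geq3$. Moreover, $|\phi'|\geq4$ wherever $|\phi|<5$.
 \item $R(s)=1$ for $s\leq1$, and $R(s)=1+\omega(s-1)(s^{2/5}-1)$ for $s\geq1$.
\end{itemize}
Note that $R$ is nondecreasing, $R(s+1)\leq2R(s)$, and $R(s)\leq s$ for $s\geq1$. Define
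\begin{align*}
 R_i=R(t-i),\qquad\xi_i=z_i/R_i.
\end{align*}
Thus older levels are stored at larger scales. The exponent $2/5$ is above $1/3$, which will bound the third derivative of the cost. It is below $1/2$, so that
\begin{align}
 \textstyle\sum_iR'(t-i)^2\leq C\qquad\text{for all }t. \label{eq:speed}
\end{align}

\paragraph{Positions and tables.}
We read $\xi_0,\ldots,\xi_n$ as the digits of a reflected binary code. Componentwise, let
\begin{align*}
 u^{(n+1)}=0,\qquad u^{(j)}=\sg(\xi_j)\big(2^{n-j-1}+u^{(j+1)}\big),\qquad u=u^{(0)}+2^n-\tfrac12.
\end{align*}
By induction $|u^{(j)}|\leq2^{n-j}-\frac12$, so $u\in[0,W-1]^k$. The integer points of this box are the \emph{vertices}, and its closed unit grid cubes are the \emph{cells}.

An instance is given by \emph{tables} $v_{n+1},\ldots,v_T$, each of which maps vertices to $\{-6,6\}^k$. We call $v_T$ the \emph{label}. We require that
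\begin{enumerate}
 \item[(T1)] on the vertices of any one cell, at most two tables are nonconstant;
 \item[(T2)] component $a$ of the label is $-6$ where $u_a=0$, and is $6$ where $u_a=W-1$.
\end{enumerate}
A cell is \emph{mixed} if every component of the label takes both values on its vertices. On the cell $\nu+[0,1]^k$, extend each table by multilinear interpolation in the variables $\omega(u_a-\nu_a)$. The extensions are smooth, with values in $[-6,6]^k$ and with derivatives of order at most three bounded by $C$. At a point of a cell, all their derivatives are determined by the entries at the vertices of that cell.

\paragraph{The cost.}
Define the residuals
\begin{align*}
 r_i=\sigma(\xi_i)-\phi(\xi_{i-1})\quad(1\leq i\leq n),\qquad
 r_i=\sigma(\xi_i)-v_i(u)\quad(n<i\leq T),\qquad
 r_{T+1}=\prod_{a=1}^k\alpha(\xi_{T,a}).
\end{align*}
For real $m$, let $S_m=\sum_{i=1}^{T+1}\omega(m-i)\|r_i\|^2$. This is nondecreasing in $m$ and vanishes for $m\leq1$. Finally, let
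\begin{align}
 F_0(t,z)=-t+E+B,\qquad E=2\int_0^t\Psi(S_m)\,\mathrm{d}m,\qquad B=\sum_{i=1}^T\sum_{a=1}^k\chi\big(|z_{i,a}|-7R_i\big). \label{eq:F0}
\end{align}
In the integral, the residuals are evaluated at $(t,z)$; only the weights depend on $m$. The function $F_0$ is $C^\infty$, and $E,B\geq0$. The next two lemmas are proved in Appendix~\ref{app:hard}.

\begin{lemma}\label{lem:digits}
Fix a component and omit it from the notation. Suppose that $|r_i|<1$ for $1\leq i\leq n$ at some $\xi$. Near $\xi$, the position $u$ is either constant or equal to a constant $\pm\frac12\sg(\xi_j)$, for a single index $j$. If $\xi_0\leq-3$ then $u=0$, and if $\xi_0\geq3$ then $u=W-1$.
\end{lemma}

\begin{lemma}\label{lem:smooth}
The third derivative of $F_0$ has operator norm at most $C$ everywhere.
\end{lemma}

The boundary condition on the label provides the lower bound needed for linking.

\begin{lemma}\label{lem:link}
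If $z_0+z_T=0$, then $F_0(t,z)\geq-2T$.
\end{lemma}

\begin{proof}
This is clear for $t\leq2T$. For $t>2T$ it suffices to show that $S_{T+2}\geq1$, because then $F_0\geq-t+2(t-T-2)\geq-4$.

Suppose that $S_{T+2}<1$. Then every residual has norm less than $1$. Since $r_{T+1}<1$, some component has $|\xi_{T,a}|>4$. Say $\xi_{T,a}>4$; the other case is symmetric. We have $R_T/R_0\geq2^{-2/5}>3/4$, so $\xi_{0,a}=-\xi_{T,a}R_T/R_0<-3$. Lemma~\ref{lem:digits} gives $u_a=0$, and (T2) gives $r_{T,a}>10$. This is a contradiction.
\end{proof}

We now come to the main property: every approximate critical point carries a correct password and lies over a mixed cell.

\begin{proposition}\label{prop:critical}
There is an absolute constant $c_0>0$ such that $\|\nabla F_0(t,z)\|\leq c_0$ implies $\|r_i\|<1$ for $1\leq i\leq T$ and $|v_{T,a}(u)|<6$ for all $a$. In particular, every cell containing $u$ is mixed.
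\end{proposition}

\begin{proof}
Let $\eta=\|\nabla F_0(t,z)\|<1$. Write $e_{i,a}=\partial E/\partial z_{i,a}$ and, for $i\geq1$, $b_{i,a}=\omega(|z_{i,a}|-7R_i)$.

\emph{Step 1: $E$ and $B$ do not cancel.}
If $b_{i,a}>0$, then $|\xi_{i,a}|>7$. In that range $\phi$, $\sg$ and $\alpha$ are locally constant. So $E$ depends on $z_{i,a}$ only through $r_{i,a}$, which has the sign of $z_{i,a}$. Since $\Psi'\geq0$ and $\sigma'\geq0$, the derivatives of $E$ and $B$ in $z_{i,a}$ do not have opposite signs. Therefore
\begin{align*}
 \|e\|\leq\eta,\qquad\|b\|\leq\eta.
\end{align*}
In particular $b_{i,a}<1$. Hence $|\xi_{i,a}|<8$ for all $i\geq1$, and $\sigma$ acts as the identity near these values.

\emph{Step 2: the clock.}
Differentiating~\eqref{eq:F0} gives
\begin{align*}
 \frac{\partial F_0}{\partial t}=-1+2\Psi(S_t)-\sum_{i\geq0,\,a}R'(t-i)\,\xi_{i,a}e_{i,a}-7\sum_{i\geq1,\,a}R'(t-i)\,b_{i,a}.
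\end{align*}
We have $e_{i,a}=0$ unless $|\xi_{i,a}|<9$. So~\eqref{eq:speed} and Cauchy--Schwarz give $|2\Psi(S_t)-1|\leq C\eta$. If $c_0$ is small enough, then
\begin{align}
 3/8\leq S_t\leq5/8. \label{eq:half}
\end{align}
Consequently $\|r_i\|<1$ whenever $t\geq i+1$. Moreover, near our point,
\begin{align}
 \textstyle E=2\sum_{i=1}^{T+1}\chi(t-i)\|r_i\|^2. \label{eq:Elocal}
\end{align}
If $t>T+1$ and $r_{T+1}\neq0$, then $|\xi_{T,a}|<5$ and $|r_{T,a}|<1$ for all $a$, and the conclusion follows. So assume that $t\leq T+1$ or $r_{T+1}=0$. Then the last residual contributes neither to $S_t$ nor to $e$. We show that this contradicts~\eqref{eq:half}.

\emph{Step 3: the weighted residuals are small.}
Fix a component and omit it from the notation. Put $p_0=0$ and $p_i=4\chi(t-i)r_i$ for $1\leq i\leq T$, and let $\beta_i=|p_i|/R_i$. Differentiating~\eqref{eq:Elocal} gives
\begin{align*}
 R_ie_i=\begin{cases}
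 p_i-\phi'(\xi_i)p_{i+1}+\zeta_i&\text{if }0\leq i<n,\\
 p_n+\zeta_n&\text{if }i=n,\\
 p_i&\text{if }n<i\leq T.
 \end{cases}
\end{align*}
Here $\zeta_i$ collects the terms which arise through $u$. It vanishes unless $t>n+1$ and $|\xi_i|<1$. Let $j$ be the least index in $\{0,\ldots,n-1\}$ with $|\phi'(\xi_j)|<4$, or $j=n$ if there is none. We use every equation except the one with index $j$.

For $i<j$ we have $|\phi'(\xi_i)|\geq4$. Hence $|\xi_i|>2$ and $\zeta_i=0$. With $R_i\leq2R_{i+1}$, this gives $\beta_{i+1}\leq(\beta_i+|e_i|)/2$. Since $\beta_0=0$, the triangle inequality in $\ell^2$ yields $\sum_{i\leq j}\beta_i^2\leq\sum_{i<j}e_i^2$.

For $i>j$ we claim that $\beta_i=|e_i|$. This is clear for $i>n$, so let $j<i\leq n$. If $t\leq i+1$, then $p_{i+1}=\zeta_i=0$. If $t>i+1$, then $|r_{j+1}|,\ldots,|r_i|<1$. The choice of $j$ gives $|\phi(\xi_j)|\geq5$, so $|\xi_{j+1}|>4$ and $\phi(\xi_{j+1})=6$. By induction $|\xi_i|>4$, and so $\phi'(\xi_i)=\zeta_i=0$. The claim follows.

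Summing over components, we obtain $\sum_{i,a}\beta_{i,a}^2\leq\eta^2$.

\emph{Step 4: conclusion.}
Since $(\omega^2)'\leq4\omega$, we have $\omega^2\leq4\chi$. In particular $\chi(1)\geq1/4$, so $4\chi(s)\geq s\geq R(s)$ for $s\geq1$. Thus $|r_{i,a}|\leq\beta_{i,a}$ for all levels with $t\geq i+1$.

At most one level has $0<t-i<1$. For that level, $R_i=1$ and $|r_{i,a}|\leq14$, so
\begin{align*}
 \omega(t-i)\,r_{i,a}^2\leq14^{3/2}\big(\omega(t-i)^2|r_{i,a}|\big)^{1/2}\leq53\sqrt{\beta_{i,a}}.
\end{align*}
Altogether, $S_t\leq\eta^2+106\sqrt\eta$. This contradicts~\eqref{eq:half} if $c_0$ is small enough.
\end{proof}

\section{Lower bounds}\label{sec:lower}

It remains to choose the tables. Call a point a \emph{solution} if $\|\nabla F_0\|\leq c_0$ there. We count the output of an algorithm as one of its queries. By conditioning on its random bits, we may assume that the algorithm is deterministic. A query determines $\xi$ and $u$ without reference to the tables. We assign to it a cell containing $u$, by a fixed rule. The answer depends only on the table entries at the vertices of that cell.

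For $k=1$, locating the mixed cell takes order $n$ comparisons. We make each comparison cost order $n$ queries.

\begin{proposition}\label{prop:one}
Let $k=1$ and let $n$ be large enough. There are random tables satisfying (T1) and (T2) for which any algorithm making at most $n^2/64$ queries finds a solution with probability less than $1/2$.
\end{proposition}

\begin{proof}
Let $J=\lfloor(W-1)/n\rfloor$. For $1\leq b\leq J$, \emph{block} $b$ consists of the $n$ cells between the vertices $(b-1)n$ and $bn$. Draw passwords $w_0,\ldots,w_J\in\{-6,6\}^n$ and an index $b^*\in\{1,\ldots,J\}$, uniformly and independently.

At the vertex $(b-1)n+l$, where $0\leq l\leq n$, the word $(v_{n+1},\ldots,v_{2n})$ takes its first $l$ letters from $w_b$ and its other letters from $w_{b-1}$. Vertices beyond $Jn$ carry $w_J$. The label is $-6$ up to and including the vertex $(b^*-1)n$, and is $6$ afterwards. Then (T1) and (T2) hold, and the only mixed cell is in block $b^*$.

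To answer a query, read the tables $v_{n+1},v_{n+2},\ldots$ on its cell in order, and stop as soon as $|r_i|\geq1$. Later tables do not affect the answer. Indeed, for $m\leq i+1$ their weights vanish with all derivatives. For $m\geq i+1$ we have $S_m\geq1$, where $\Psi$ equals $1$ and all its derivatives vanish. If the reading reaches the label in a cell of block $b$, we say that the block is \emph{opened}. We then reveal whether $b<b^*$, $b=b^*$ or $b>b^*$, which determines the label on that block. (Beyond $Jn$ the label is known.) By Proposition~\ref{prop:critical}, querying a solution opens block $b^*$.

Each position in the word requires reading one password letter, except for at most one position which requires two. Given the past, unread letters are independent and uniform. So at an ordinary position, an unread letter stops the reading with probability at least $1/2$. Hence a query reads at most $2+2=4$ new letters in expectation.

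If block $b$ has been opened, at least $n$ letters of $w_{b-1}$ and $w_b$ have been read. Each password serves at most two blocks. So $Q$ queries open at most $8Q/n$ blocks in expectation. By Markov's inequality, they open more than $n/2$ blocks with probability at most $16Q/n^2\leq1/4$.

Now fix the passwords. Until block $b^*$ is opened, each newly opened block yields one of two answers, and these answers determine the run. So block $b^*$ is among the first $\lfloor n/2\rfloor$ opened blocks for at most $2^{n/2}$ values of $b^*$. The probability of success is therefore at most $1/4+2^{n/2}/J$, which is less than $1/2$ for large $n$.
\end{proof}

For $k=2$ bisection is no longer possible, and we do not need passwords.

\begin{proposition}\label{prop:two}
Let $k=2$, let $n$ be large enough, and let $K=\lfloor\sqrt W/20\rfloor$. There are random tables satisfying (T1) and (T2) for which any algorithm making at most $K-2$ queries finds a solution with probability less than $1/2$.
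\end{proposition}

\begin{proof}
Let all tables other than the label be constant. Put $D=200K$, so that $KD\leq W/2$. Let $\theta_1=0$, and let $\theta_2,\ldots,\theta_K$ be independent and uniform in $[0,1]$. Let $g$ be the continuous function with $g(0)=0$ and slope $\theta_j$ on $[(j-1)D,jD]$. For a vertex $(\mu,\nu)$ with $\mu\leq KD$, put $h=\nu-g(\mu)$. Define
\begin{align*}
 \mathcal A_1=\{\mu=0\}\cup\{\mu\leq KD,\ 5\leq h\leq15\},\qquad
 \mathcal A_2=\{\nu=0\}\cup\{\mu\leq KD,\ 0\leq h\leq10\}.
\end{align*}
Component $a$ of the label is $-6$ on $\mathcal A_a$ and $6$ elsewhere. Then (T1) and (T2) hold.

Consider a cell between columns $\mu$ and $\mu+1$.
\begin{itemize}
 \item If $\mu=0$, then $h=\nu$. The second component varies only on the cell between rows $10$ and $11$, whose vertices all lie in $\mathcal A_1$.
 \item If $1\leq\mu<KD$, then $h$ varies by at most $2$ on the cell. If the first component varies, then either $3\leq h\leq7$ at all four vertices, or $13\leq h\leq17$ at all four. In both cases the second component is constant.
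 \item If $\mu>KD$, the first component is constant.
\end{itemize}
Hence every mixed cell has a vertex in column $KD$ with $0\leq h\leq15$.

Compare the true run with an auxiliary run, in which query $j$ is answered with $KD$ replaced by $(j+1)D$ in the definitions of $\mathcal A_1$ and $\mathcal A_2$. Call auxiliary query $j$ \emph{lucky} if its cell has a vertex with $(j+1)D<\mu\leq KD$ and $0\leq h\leq15$. If no query is lucky, the two runs agree. Since $j\leq K-2$, they then find no solution.

Auxiliary query $j$ is a function of $\theta_1,\ldots,\theta_j$. For $\mu>(j+1)D$, the value $g(\mu)$ is $D\theta_{j+1}$ plus a function of the other slopes. Conditioning on those slopes, each of the four vertices qualifies with probability at most $15/D$. So some query is lucky with probability at most $60K/D=3/10$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
First let $k\in\{1,2\}$. Write $x=(t,z_1,\ldots,z_T)$ and $c_1=c_0/4$, and define
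\begin{align*}
 F(y,x)=F_0(t,\,y-z_T,\,z_1,\ldots,z_T)-c_1\big(\sqrt{1+\|y\|^2}-1\big).
\end{align*}
The linear change of variables and its inverse have norm at most $2$, and the last term has gradient of norm at most $c_1$. So $\|\nabla F\|\leq c_1$ implies $\|\nabla F_0\|\leq c_0$ at the corresponding point. A query to $F$ can be answered with one query to $F_0$.

By Lemma~\ref{lem:smooth}, $F$ has a $C_1$-Lipschitz continuous Hessian, for an absolute constant $C_1$. By Lemma~\ref{lem:link}, $F(0,x)\geq-2T$. Also $F(y,0)=-c_1(\sqrt{1+\|y\|^2}-1)$, since $E$ and $B$ vanish at $x=0$.

Now rescale:
\begin{align*}
 f=aF(\cdot/b),\qquad b=\sqrt{\frac{C_1\eps}{c_1L}},\qquad a=\frac{\eps b}{c_1}.
\end{align*}
Then $f$ has an $L$-Lipschitz continuous Hessian, and its $\eps$-critical points correspond to the points where $\|\nabla F\|\leq c_1$. Choose the largest $n$ with $2Ta\leq\Delta$. Since $a$ is a constant multiple of $\delta$, we have $n=\Theta(N)$. We also have $f(0,x)\geq-\Delta$ and $f(y,0)\leq\min(0,\Delta-\eps\|y\|)$. This proves a) and b), with $3\Delta/\eps$ in place of $5\Delta/\eps$. Propositions~\ref{prop:one} and~\ref{prop:two} give c).

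For $k>2$, take the function built for $k=2$ and subtract $\eps^2\|y'\|^2/\Delta$, where $y'\in\reals^{k-2}$ holds the new variables. This preserves a) and c). It also gives b), because $\|(y,y')\|\geq5\Delta/\eps$ forces $\|y\|\geq3\Delta/\eps$ or $\|y'\|\geq4\Delta/\eps$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem[Agarwal et~al.(2021)]{ABBC21} N.~Agarwal, N.~Boumal, B.~Bullins and C.~Cartis. Adaptive regularization with cubics on manifolds. \emph{Math. Program.} 188, 2021. arXiv:1806.00065.

\bibitem[Ambrosetti and Rabinowitz(1973)]{AR73} A.~Ambrosetti and P.~H. Rabinowitz. Dual variational methods in critical point theory and applications. \emph{J. Funct. Anal.} 14, 1973.

\bibitem[Barutello and Terracini(2007)]{BT07} V.~Barutello and S.~Terracini. A bisection algorithm for the numerical mountain pass. \emph{NoDEA} 14, 2007.

\bibitem[Bourgain(1986)]{Bou86} J.~Bourgain. The metrical interpretation of superreflexivity in Banach spaces. \emph{Israel J. Math.} 56, 1986.

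\bibitem[Bubeck and Mikulincer(2024)]{BM24} S.~Bubeck and D.~Mikulincer. How to trap a gradient flow. \emph{SIAM J. Comput.} 53, 2024.

\bibitem[Carmon et~al.(2020)]{CDHS20} Y.~Carmon, J.~C. Duchi, O.~Hinder and A.~Sidford. Lower bounds for finding stationary points I. \emph{Math. Program.} 184, 2020.

\bibitem[Cartis et~al.(2011)]{CGT11} C.~Cartis, N.~I.~M. Gould and Ph.~L. Toint. Adaptive cubic regularisation methods for unconstrained optimization. Part II. \emph{Math. Program.} 130, 2011.

\bibitem[Choi and McKenna(1993)]{CM93} Y.~S. Choi and P.~J. McKenna. A mountain pass method for the numerical solution of semilinear elliptic problems. \emph{Nonlinear Anal.} 20, 1993.

\bibitem[Daskalakis et~al.(2021)]{DSZ21} C.~Daskalakis, S.~Skoulakis and M.~Zampetakis. The complexity of constrained min-max optimization. \emph{STOC}, 2021.

\bibitem[Dauphin et~al.(2014)]{DPG14} Y.~Dauphin, R.~Pascanu, C.~Gulcehre, K.~Cho, S.~Ganguli and Y.~Bengio. Identifying and attacking the saddle point problem in high-dimensional non-convex optimization. \emph{NIPS}, 2014.

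\bibitem[Dragomir et~al.(2026)]{DJSB26} R.-A. Dragomir, X.~Jiang, B.~Sun and N.~Boumal. A practical randomized trust-region method to escape saddle points in high dimension. arXiv:2603.15494, 2026.

\bibitem[E et~al.(2002)]{ERV02} W.~E, W.~Ren and E.~Vanden-Eijnden. String method for the study of rare events. \emph{Phys. Rev. B} 66, 2002.

\bibitem[E and Zhou(2011)]{EZ11} W.~E and X.~Zhou. The gentlest ascent dynamics. \emph{Nonlinearity} 24, 2011.

\bibitem[Fang and Ghoussoub(1992)]{FG92} G.~Fang and N.~Ghoussoub. Second-order information on Palais--Smale sequences in the mountain pass theorem. \emph{Manuscripta Math.} 75, 1992.

\bibitem[Goyens and Royer(2024)]{GR24} F.~Goyens and C.~W. Royer. Riemannian trust-region methods for strict saddle functions with complexity guarantees. arXiv:2402.07614, 2024.

\bibitem[G\"urb\"uzbalaban and Overton(2012)]{GO12} M.~G\"urb\"uzbalaban and M.~L. Overton. On Nesterov's nonsmooth Chebyshev--Rosenbrock functions. \emph{Nonlinear Anal.} 75, 2012.

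\bibitem[Henkelman and J\'onsson(1999)]{HJ99} G.~Henkelman and H.~J\'onsson. A dimer method for finding saddle points on high dimensional potential surfaces using only first derivatives. \emph{J. Chem. Phys.} 111, 1999.

\bibitem[Hirsch et~al.(1989)]{HPV89} M.~D. Hirsch, C.~H. Papadimitriou and S.~A. Vavasis. Exponential lower bounds for finding Brouwer fixed points. \emph{J. Complexity} 5, 1989.

\bibitem[Hollender and Zampetakis(2025)]{HZ25} A.~Hollender and M.~Zampetakis. The computational complexity of finding stationary points in non-convex optimization. \emph{Math. Program.} 213, 2025.

\bibitem[Levitt and Ortner(2017)]{LO17} A.~Levitt and C.~Ortner. Convergence and cycling in walker-type saddle search algorithms. \emph{SIAM J. Numer. Anal.} 55, 2017.

\bibitem[Lewis and Pang(2011)]{LP11} A.~S. Lewis and C.~H.~J. Pang. Level set methods for finding critical points of mountain pass type. \emph{Nonlinear Anal.} 74, 2011.

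\bibitem[Mor\'e and Munson(2004)]{MM04} J.~J. Mor\'e and T.~S. Munson. Computing mountain passes and transition states. \emph{Math. Program.} 100, 2004.

\bibitem[Mor\'e and Sorensen(1983)]{MS83} J.~J. Mor\'e and D.~C. Sorensen. Computing a trust region step. \emph{SIAM J. Sci. Stat. Comput.} 4, 1983.

\bibitem[Nesterov and Polyak(2006)]{NP06} Yu.~Nesterov and B.~T. Polyak. Cubic regularization of Newton method and its global performance. \emph{Math. Program.} 108, 2006.

\bibitem[Rabinowitz(1986)]{Rab86} P.~H. Rabinowitz. \emph{Minimax Methods in Critical Point Theory with Applications to Differential Equations}. AMS, 1986.

\bibitem[Skufca et~al.(2006)]{SYE06} J.~D. Skufca, J.~A. Yorke and B.~Eckhardt. Edge of chaos in a parallel shear flow. \emph{Phys. Rev. Lett.} 96, 2006.

\bibitem[Vavasis(1993)]{Vav93} S.~A. Vavasis. Black-box complexity of local minimization. \emph{SIAM J. Optim.} 3, 1993.

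\bibitem[Yin et~al.(2019)]{YZZ19} J.~Yin, L.~Zhang and P.~Zhang. High-index optimization-based shrinking dimer method for finding high-index saddle points. \emph{SIAM J. Sci. Comput.} 41, 2019.

\end{thebibliography}

\appendix

\section{Proofs from Sections~\ref{sec:algo} and~\ref{sec:k}: local estimates}\label{app:algo}

\begin{proof}[Proof of Lemma~\ref{lem:jacobi}]
The curvature operator in the Jacobi equation is symmetric, and its nonzero eigenvalues are sectional curvatures multiplied by $\|s\|^2$. Hence $\|J''\|\leq10^{-8}\|J\|$. Let $a=\|J(0)\|+\|J'(0)\|$ and $m=\max_{[0,1]}\|J\|$. Taylor's formula gives $\|J(t)-J(0)-tJ'(0)\|\leq10^{-8}m/2$ on $[0,1]$. Thus $m\leq2a$, and the inequality follows. Finally, $\mathrm{D}\Exp_x(s)[v]=J(1)$ when $J(0)=0$ and $J'(0)=v$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tr}]
Let $s=p'-p$, $g=\nabla q(p)$ and $H=\nabla^2q$. By the optimality conditions for the trust-region subproblem \citep{MS83}, there is $\mu\geq0$ with
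\begin{align*}
 g+Hs=-\mu s,\qquad H+\mu I\succeq0,\qquad\mu(1-\|s\|)=0.
\end{align*}
Hence $d=\frac12\inner{s}{(H+\mu I)s}+\frac\mu2\|s\|^2\geq\mu/2$. This gives the bounds on $\nabla q(p')=-\mu s$ and on $H$. Also $\inner gs\leq0$, so $q(p+ts)-q(p)=-t^2d+t(1-t)\inner gs\leq0$ for $t\in[0,1]$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:detour}]
The length is $2\tau+\|a-b\|$. Let $\lambda=-\lambda_1(x)>0$. For $t\geq0$ we have $q_x(a+tv)\leq q_x(a)-\lambda t^2/2$, and likewise for $b$. This settles the first and last segments. Since $\nabla^2q_x\succeq-\lambda I$, the values on the middle segment exceed the larger of its two end values by at most $\lambda\|a-b\|^2/8=\lambda\tau^2/2$. Each end has dropped by at least this amount.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:phi}]
We use that $A$ and $H$ commute, $A\succeq2I$, $A\succeq H$ and $\|A^{-1}H\|\leq1$.

(i) Write $s=-\theta w$, with $0<\theta\leq1$. Then
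\begin{align*}
 q_x(ts)-f(x)=-t\theta\inner{w}{Aw}+\tfrac12t^2\theta^2\inner{w}{Hw}\leq-\tfrac12t\theta\inner{w}{Aw}\leq-t\|s\|^2.
\end{align*}
Since $\|ts\|\leq1$, the model error is at most $t\|s\|^2/6$.

(ii) Here $\|w\|<1$, so $s'=-HA^{-1}w$ has norm less than $1$. Moreover $g+Hs'=(A^2-H^2)A^{-1}w=4A^{-1}w$ has norm at most $2$. By~\eqref{eq:taylor}, the gradient at $\Exp_x(s')$ has norm at most $5/2\leq\eps$.

(iii) Work in a parallel frame along a unit-speed geodesic, and let dots denote derivatives, which exist almost everywhere. We have $\dot g=H\dot x$ and $\|\dot H\|\leq1$. The operator $Y=\int_0^\infty e^{-\tau A}\dot He^{-\tau A}\,\mathrm{d}\tau$ satisfies $AY+YA=\dot H$ and $\|Y\|\leq1/4$.

Differentiating $A^2=H^2+4I$ gives $A\dot A+\dot AA=H\dot H+\dot HH$, whose unique solution is $\dot A=HY+YH$. Using $A^{-1}YA=A^{-1}\dot H-Y$, we get
\begin{align*}
 A^{-1}\dot A=(A^{-1}H)Y+(A^{-1}\dot H-Y)(A^{-1}H),\qquad\text{so}\qquad\|A^{-1}\dot A\|\leq\tfrac14+\tfrac12+\tfrac14=1.
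\end{align*}
Thus $\dot w=A^{-1}H\dot x-A^{-1}\dot Aw$ has norm at most $1+\|w\|$. It follows that $\|\dot s\|\leq\|\dot w\|/\max(1,\|w\|)\leq2$. The velocity of $\Phi(x)$ is $J(1)$, for the Jacobi field with $J(0)=\dot x$ and $J'(0)=\dot s$. By Lemma~\ref{lem:jacobi}, its norm is at most $9/2$.
\end{proof}

\section{Proof of the lemmas in Section~\ref{sec:hard}: positions and regularity}\label{app:hard}

\begin{proof}[Proof of Lemma~\ref{lem:digits}]
The bound on the residuals gives two rules, for $0\leq i<n$. If $|\xi_i|\leq2$, then $\xi_{i+1}<-5$. If $|\xi_i|\geq3$, then $\xi_{i+1}>5$. Also, if $\sg(\xi_i)=1$ for all $j<i\leq n$, then $u^{(j)}=\sg(\xi_j)(2^{n-j}-\frac12)$. This proves the statements about $|\xi_0|\geq3$.

If all digits have $|\xi_i|>2$, then $u$ is locally constant. Otherwise, let $j$ be the first index with $|\xi_j|\leq2$. By the two rules, the later digits, if any, exceed $5$ in absolute value and have signs $-,+,\ldots,+$. So, locally, $u^{(j+1)}=-(2^{n-j-1}-\frac12)$ and $u^{(j)}=\frac12\sg(\xi_j)$. The earlier digits only change the sign and add constants.
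\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Regard $P(m,\xi)=\Psi(S_m)$ as a function of independent variables $m$ and $\xi$.

\emph{Step 1: the derivatives of $P$ of orders one to three have norm at most $C$.}
They vanish where $S_m\geq1$. It therefore suffices to bound the derivatives of $S_m$ at points where $S_m<1$.

If $m\leq n+1$, the terms which involve tables vanish with all their derivatives. If $m>n+1$, then Lemma~\ref{lem:digits} applies. Locally, $u$ then depends on at most $k$ coordinates and has bounded derivatives. By (T1), at most two tables have a nonzero derivative at $u$.

In either case, each relevant residual is bounded and has bounded derivatives, and these involve a bounded number of coordinates. Conversely, each coordinate is involved in a bounded number of residuals. At most one weight $\omega(m-i)$ has a nonzero derivative. This sparsity bounds the operator norms of the second and third derivatives of $S_m$, and also $\partial S_m/\partial m$. It further gives $\|\nabla_\xi S_m\|^2\leq C\sum_i\omega(m-i)^2\|r_i\|^2\leq C$.

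Note that the derivatives of $P$ involve only those coordinates $\xi_{i,a}$ with $i<m$ and $|\xi_{i,a}|<9$.

\emph{Step 2: the change of scale.}
Fix $m\leq t$ and put $s=1+t-m$. Let $\varrho=1/R$. For $\tau\geq0$ and $0\leq j\leq3$, we have $|\varrho^{(j)}(\tau)|\leq C(1+\tau)^{-2/5-j}$. For $j\in\{1,2,3\}$, the $j$th derivative of $\xi_{i,a}=z_{i,a}\varrho(t-i)$ along a unit vector $(\dot t,\dot z)$ is
\begin{align*}
 z_{i,a}\,\varrho^{(j)}(t-i)\,\dot t^{\,j}+j\,\dot z_{i,a}\,\varrho^{(j-1)}(t-i)\,\dot t^{\,j-1}.
\end{align*}
On the coordinates which matter, $|z_{i,a}|<9R_i$ and $1+t-i\geq s$. The first term is then at most $C(1+t-i)^{-j}$ in absolute value. So the Euclidean norm over these coordinates is at most
\begin{align*}
 C\big(s^{1/2-j}+s^{3/5-j}\big)\leq Cs^{-2j/5}.
\end{align*}
By Step~1 and the chain rule, the $j$th derivative of $P(m,\xi(t,z))$ with respect to $(t,z)$ has norm at most $Cs^{-2j/5}$.

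\emph{Step 3: the integral.}
Differentiate $E=2\int_0^tP(m,\xi(t,z))\,\mathrm{d}m$ three times. The term in which all derivatives fall on the integrand is bounded by $C\int_1^\infty s^{-6/5}\,\mathrm{d}s$, which is finite. The other terms are derivatives of order at most two of $(m,t,z)\mapsto P(m,\xi(t,z))$, evaluated at $m=t$. They are bounded by Steps~1 and~2.

\emph{Step 4: the term $B$.}
Each summand of $B$ vanishes near $z_{i,a}=0$. Elsewhere, put $w=\operatorname{sign}(z_{i,a})\dot z_{i,a}-7R'(t-i)\dot t$. The third derivative of the summand along $(\dot t,\dot z)$ is
\begin{align*}
 \chi'''w^3-21\chi''wR''(t-i)\,\dot t^{\,2}-7\chi'R'''(t-i)\,\dot t^{\,3}.
\end{align*}
The derivatives of $\chi$ are bounded. By~\eqref{eq:speed}, the numbers $w$ have bounded $\ell^2$ norm. The sums $\sum_i|R''(t-i)|$ and $\sum_i|R'''(t-i)|$ are bounded too. Hence the third derivative of $B$ is bounded.
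\end{proof}

\end{document}
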